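# Extra zeros of algebraic $p$-adic $L$-functions: the de Rham case, and the conjecture $C_{EP}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be odd. Benois computed the leading term of Perrin-Riou's module of $p$-adic $L$-functions at an extra zero for representations that are crystalline at $p$. We define this module for all de Rham representations and prove the leading term formula for it. We assume neither semisimplicity of Frobenius, nor the weak Leopoldt conjecture, nor non-vanishing of the $\mathcal L$-invariant. The main tool is a norm on the determinant of local Iwasawa cohomology, defined at the boundary of weight space. It also yields the conjecture $C_{EP}(V)$ of Fontaine and Perrin-Riou for every de Rham representation $V$.

## 1. Introduction

### Previous results

Let $V$ be a $p$-adic representation of $G_{\mathbb Q}$ and put $V^\vee=V^*(1)$. Benois [Be14, Theorem 5.2.5] computes, up to a $p$-adic unit, the leading term at $s=0$ of Perrin-Riou's algebraic $p$-adic $L$-function. Besides regularity and the vanishing conditions expected in motivic weight $\le-2$, he assumes that:

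- $V$ is crystalline at $p$;
- $\varphi$ is semisimple at $1$ and $p^{-1}$;
- the weak Leopoldt conjecture holds for $V$ and $V^\vee$;
- the $\mathcal L$-invariant is nonzero.

Beyond the crystalline case one has Pottharst's Selmer complexes [Po]. For semistable $V$, Benois [Be15] proved that they are torsion when the $\mathcal L$-invariant is nonzero. Their characteristic ideals determine a function only up to $\Lambda[1/p]^\times$, so they say nothing about the valuation of its leading term. Under the Panchishkin condition there is an integral structure, but comparing it with Bloch–Kato invariants requires a local conjecture (see [FK]).

That conjecture is $C_{EP}$ [FP, III.4.5.4]. It expresses the compatibility of the Bloch–Kato conjecture with the functional equation. The main cases known to me are:

- representations that become crystalline over an abelian extension of $\mathbb Q_p$ [BK, BB], and certain semistable ones [Bg02];
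- two-dimensional representations of $G_{\mathbb Q_p}$ [Na17b, RJ];
- representations with finite image [Br];
- $\mathbb Q_p(n)$ over an arbitrary local field [FKM].

For trianguline representations, Nakamura [Na17] constructed $\varepsilon$-isomorphisms after inverting $p$ and left their integrality open. Ishida and Nakamura [IN] reduced the cyclotomic $\varepsilon$-conjecture, again with $p$ inverted, to Hodge–Tate weight zero.

### What is new

**Theorem A** (§4) constructs a canonical integral structure on the determinant of the Iwasawa cohomology of any de Rham $(\varphi,\Gamma)$-module, and computes it at every de Rham character. It implies **$C_{EP}(V)$ for all de Rham $V$**.

**Theorem B** (§5) uses this structure to define an algebraic $p$-adic $L$-function, up to $\Lambda^\times$, for any $V$ that is de Rham at $p$. It gives the extra zero formula without any of the four assumptions listed above, and recovers Benois's formula in his setting.

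The formulas hold up to $p$-adic units, as Benois's does. We do not prove the analytic extra zero conjecture or the non-vanishing of $\mathcal L$-invariants.

## 2. Notation and quoted results

Let $E/\mathbb Q_p$ be finite, with integers $O$, uniformizer $\varpi$ and residue field $k$. We enlarge $E$ when convenient; all constructions commute with this. We normalize $|p|=p^{-1}$ and $v(p)=1$, write $a\sim b$ for $|a|=|b|$, and ignore signs in determinants.

Write $\Gamma=\operatorname{Gal}(\mathbb Q_p(\mu_{p^\infty})/\mathbb Q_p)=\Delta\times\Gamma_1$. Let $\chi$ be the cyclotomic character and choose $\gamma$ with $\chi(\gamma)=1+p$. Put $X=\gamma-1$ and $\Lambda=O[[X]]$. Let $\mathcal H$ be the Bézout domain of analytic functions on $|X|<1$, with fraction field $\mathcal K$. Put
$$s=\nabla=\log(1+X)/\log\chi(\gamma).$$
We have $\mathcal H^\times=E^\times\Lambda^\times$. A unit on an open or closed disc has constant absolute value.

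Let $D$ be a $(\varphi,\Gamma)$-module of rank $d$ over the Robba ring $\mathcal R$, with variable $\pi$ and $t=\log(1+\pi)$. Let $D^{[r,1)}$ be its model on $r\le|\pi|<1$, for $r$ near $1$. The operator $\psi$ maps $D^{[r^{1/p},1)}$ to $D^{[r,1)}$. Iterating $x=\psi x-(\psi-1)x$ therefore gives
$$(\psi-1)x\in D^{[r,1)}\ \Longrightarrow\ x\in D^{[r,1)}.\tag{1}$$

A *frame* of $D$ is a basis $\mathbf e$ of $\det D$ on which $\varphi$ and $\Gamma$ act by scalars. It is unique up to $E^\times$. Write $\varphi\mathbf e=a_D\mathbf e$. If $D=D_{\rm rig}(V)$ and $T\subset V$ is a stable lattice, we call $\mathbf e$ *integral* when it generates $\det D^\dagger(T)$.

**(F1) Iwasawa cohomology** ([KPX, §4.4], [Po], [CC]). The complex
$$C_{\rm Iw}(D)=[D^\Delta\xrightarrow{\psi-1}D^\Delta],$$
in degrees $1,2$, is perfect over $\mathcal H$. Its first cohomology $M(D)$ is finitely generated of rank $d$. The torsion of $M(D)$ and the second cohomology are finite-dimensional over $E$. The fibre at a character $\xi$ of $\Gamma/\Delta$ is $R\Gamma(D(\xi^{-1}))$. At $X=0$, an element $x\in M(D)$ gives the class $x(0)=[x,y]$, where $y\in D^{\psi=0}$ and $(\gamma-1)y=(\varphi-1)x$.

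For a family over an affinoid algebra $A$, the cokernel of $\psi-1$ is finite over $A$. Over the product of $\operatorname{Sp}A$ with a closed disc, the complex is perfect and commutes with specialization.

If $D=D_{\rm rig}(V)$, then $C_{\rm Iw}(D)=R\Gamma_{\rm Iw}(\mathbb Q_p,T)\otimes_\Lambda\mathcal H$, and $H^1_{\rm Iw}(\mathbb Q_p,T)=(D^\dagger(T)^{\psi=1})^\Delta$.

We write $\mathfrak d(D)=\det_{\mathcal H}^{-1}C_{\rm Iw}(D)$. This is a free $\mathcal H$-submodule of rank one of $\bigwedge^d(M(D)\otimes\mathcal K)$.

**(F2) Monodromy** [Bg08]. De Rham $(\varphi,\Gamma)$-modules are equivalent to filtered $(\varphi,N,G_{\mathbb Q_p})$-modules. For $E$ large, subrepresentations of the Weil–Deligne representation $W(D)$ correspond to saturated submodules of $D$. Changing the Hodge filtration gives a *modification* of $D$, that is, a module $D'$ with $D'[1/t]=D[1/t]$.

**(F3) Bloch–Kato theory** ([Na14], [Na17, §2]). Let $D$ be de Rham and put $t_D=D_{\rm dR}(D)/\mathrm{Fil}^0$. Set
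$$R\Gamma_f(D)=[D_{\rm cris}(D)\xrightarrow{(1-\varphi,\,\mathrm{pr})}D_{\rm cris}(D)\oplus t_D].$$
There is a triangle $R\Gamma_f(D)\to R\Gamma(D)\to R\Gamma_f(D^\vee)^*[-2]$. Cancelling the copies of $D_{\rm cris}$ by the identity gives
$$\vartheta_D:\det D_{\rm dR}(D)\xrightarrow{\sim}{\det}^{-1}R\Gamma(D).$$

Let $\iota_n$ denote the localization maps to $D_{\rm dif}$. For $u\in D_{\rm dR}(D)$ the following formulas hold.

- If $\tilde u\in D[1/t]^\Delta$ satisfies $\iota_n\tilde u\equiv u \bmod D_{\rm dif}^+(D)$ for all large $n$, then $\exp(u)=[(\gamma-1)\tilde u,(\varphi-1)\tilde u]$.
- One has $\exp^*[x,y]=u$ exactly when $\iota_nx\equiv\log\chi(\gamma)\,u \bmod(\gamma-1)D_{\rm dif}^+(D)$ for large $n$.

**The de Rham norm.** Let $h_i$ be the Hodge–Tate weights of $D$, where $\chi$ has weight $1$. Put $\Gamma^*(D)=\prod_i\Gamma^*(h_i)$, where $\Gamma^*(h)=(h-1)!$ for $h\ge1$ and $\Gamma^*(h)=(-1)^h/(-h)!$ for $h\le0$.

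Let $\varepsilon(D)$ be the local constant of $W(D)$, including its monodromy term. We use an additive character with kernel $\mathbb Z_p$ and the measure giving $\mathbb Z_p$ volume $1$. Uniformizers correspond to geometric Frobenius elements, as in [Ta].

For a frame $\mathbf e$ and a basis $\omega$ of $\det D_{\rm dR}(D)$, define $\Omega$ by
$$\iota_n(\varphi^n\mathbf e)=\Omega\,t^{\sum h_i}\omega\qquad(n\gg0).$$
Here $\Omega\in E\otimes\mathbb Q_p(\mu_{p^n})$ is an eigenvector of $\Gamma$ for a character of finite order, so $|\Omega|$ is well defined. Define a norm on $\det^{-1}R\Gamma(D)$, depending on $\mathbf e$, by
$$\|\vartheta_D(\omega)\|_{\rm dR}=\left|\frac{\varepsilon(D)}{\Gamma^*(D)\,\Omega}\right|.\tag{2}$$
The $E$-basis given by $\mathbf e$ and Nakamura's de Rham $\varepsilon$-isomorphism has norm $1$.

In this notation, **$C_{EP}(V)$ asserts that an $O$-basis of $\det_O^{-1}R\Gamma(\mathbb Q_p,T)$ has de Rham norm $1$ for an integral frame.**

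**(F4) Nakamura's results** [Na17, §§3.3, 4]. The de Rham norm is multiplicative in exact sequences and compatible with Tate duality.

Suppose $D=\mathcal R\mathbf e$ is de Rham of rank one. Then $\mathfrak d(D)$ has a basis whose specializations at all de Rham characters have de Rham norm $1$. Moreover, by the construction in [Na17, §4.1], the element $x_D\in M(D)\otimes\mathcal K$ defined by
$$(1-\varphi)x_D=\sum_{\tau\in\Delta}\tau((1+\pi)\mathbf e)\tag{3}$$
is a basis of $\mathfrak d(D)$.

## 3. A norm at the boundary of weight space

Fix $\sigma_0\in(p^{-1/(p-1)},1)$ outside $p^{\mathbb Q}$. The radius $\sigma$ always runs through the sequence $\sigma_0^{1/p^n}$.

Let $B_\sigma$ be the ring of Laurent series in $\pi$ over $E$ converging on $|\pi|=\sigma$. Every nonzero series has a unique dominant term, so $B_\sigma$ is a complete valued field. Let $B_\sigma^\natural$ be the same field in the variable $X$. It contains $\mathcal K$.

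Write $D_\sigma$ for the base change of $D^{[r,1)}$ to $B_\sigma$. Call a $B_\sigma$-norm on $D_\sigma$ **good** if it has an orthogonal basis and the operator norm satisfies $\|\gamma-1\|<\sigma$.

Since $\gamma(\pi)-\pi=(1+\pi)\varphi(\pi)$, the norm of $\gamma-1$ on $B_\sigma$ is at most $\sigma^{p-1}<\sigma$. Goodness can therefore be checked on an orthogonal basis.

**Lemma 1.** *The spectral radius of $\gamma-1$ on $D_\sigma$ is less than $1$. Good norms exist for all $\sigma$ near $1$.*

*Proof.* Take a $\Gamma_1$-invariant norm. We have $\gamma^{p^n}\to1$ in operator norm, and $(\gamma-1)^{p^n}\equiv\gamma^{p^n}-1\bmod p\mathbb Z[\gamma]$. This proves the first claim.

Choose $c<1$ larger than both this spectral radius and $\sigma^{p-1}$. Put $\|y\|'=\sup_jc^{-j}\|(\gamma-1)^jy\|$. The identity
$$(\gamma-1)^j(fy)=\sum_i\binom ji\gamma^i\big((\gamma-1)^{j-i}f\big)\,(\gamma-1)^iy$$
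gives $\|fy\|'\le|f|\,\|y\|'$. Equality holds because $B_\sigma$ is a field. Also $\|\gamma-1\|'\le c$.

Approximate $\|\cdot\|'$ by a norm with an orthogonal basis $(e_i)$, closely enough that $\|\gamma-1\|\le c'<1$. On $D_{\sigma^{1/p^n}}$, declare the vectors $\varphi^n(e_i)$ orthogonal, of lengths $\|e_i\|$. Since $\varphi^n:B_\sigma\to B_{\sigma^{1/p^n}}$ is isometric, this norm is good once $\sigma^{1/p^n}>c'$. ∎

Put $Y=(1+\pi)\gamma-1$. Part (a) below is the perturbation argument used to study $D^{\psi=0}$ by Colmez and in [KPX, §3.1]. Part (b) is the key to this paper.

**Lemma 2.** *Suppose $D_\sigma$ has a good norm.*

*(a) Letting $X$ act by $Y$ makes $D_\sigma$ a $d$-dimensional $B_\sigma^\natural$-vector space $D_\sigma^\natural$. For any good norm, every orthogonal $B_\sigma$-basis is an orthogonal $B_\sigma^\natural$-basis.*

*(b) A change of good norm multiplies the induced norms on $\det_{B_\sigma}D_\sigma$ and on $\det_{B_\sigma^\natural}D_\sigma^\natural$ by the same constant.*

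*Proof.* We have $Y-\pi=(1+\pi)(\gamma-1)$, so $\|Y-\pi\|\le c\sigma$ with $c<1$. Hence $Y$ is invertible and $\|Y^j-\pi^j\|\le c\sigma^j$ for all $j\in\mathbb Z$. For $f\in B^\natural_\sigma$, the series $f(Y)$ thus converges and $\|f(Y)-f(\pi)\|\le c|f|$.

Let $(e_i)$ be orthogonal. With the weighted maximum norm on tuples, $(f_i)\mapsto\sum f_i(\pi)e_i$ is a bijective isometry. The map $(f_i)\mapsto\sum f_i(Y)e_i$ differs from it by an operator of norm at most $c$, so it is also a bijective isometry. This proves (a).

Two norms with orthogonal bases have a common orthogonal basis [BE, Proposition 1.14]. By (a), this basis is also orthogonal for both norms over $B_\sigma^\natural$. Both constants in (b) are therefore $\prod_i\|e_i\|'/\|e_i\|$. ∎

Define $\kappa(x)=\psi((1+\pi)^{-1}x)$. From $\chi(\gamma)=1+p$ we get $\kappa(\gamma x)=(1+\pi)\gamma\kappa(x)$. By (1) and continuity, $\kappa:M(D)\to D_\sigma^\natural$ is $\mathcal H$-linear. Also $\kappa\varphi=0$, and
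$$(1-\varphi)x=\sum_{\tau\in\Delta}\tau\big((1+\pi)\varphi\kappa(x)\big)\qquad(x\in M(D)).\tag{4}$$

**Definition.** Fix a frame $\mathbf e$ and a basis $(e_i)$ orthogonal for a good norm. For $x_1,\dots,x_d\in M(D)$, write
$$e_1\wedge\dots\wedge e_d=u\,\mathbf e,\qquad\kappa(x_j)=\sum_iQ_{ij}(Y)e_i.$$
For $g\in\mathcal K$ put
$$|g\,x_1\wedge\dots\wedge x_d|_\sigma=|a_D|\;|u|_\sigma\;|g\det Q|_\sigma.\tag{5}$$
By Lemma 2(b), this seminorm on $\mathfrak d(D)$ is independent of the good norm and of the basis.

**Lemma 3.** *For $\sigma$ near $1$, the seminorm (5) is multiplicative in exact sequences and invariant under twisting by a character $\xi$ of $\Gamma/\Delta$.*

*Proof.* Take good norms on a submodule and on its quotient. Lift an orthogonal basis of the quotient and multiply its lengths by a large constant. This gives a good norm on the extension. For $x_j$ adapted to the exact sequence, $Q$ is block triangular.

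If $|\xi(\gamma)-1|<\sigma$, twisting preserves good norms. It also induces the isometric automorphism $X\mapsto\xi(\gamma)(1+X)-1$ of $B_\sigma^\natural$. ∎

**Proposition 4.** *Let $D=D_{\rm rig}(V)$, with an integral frame. If $z$ is a $\Lambda$-basis of $\det_\Lambda^{-1}R\Gamma_{\rm Iw}(\mathbb Q_p,T)$, then $|z|_\sigma\to1$.*

*Proof.* We use the following elementary fact. If $g$ is an overconvergent Laurent series over $O$ whose reduction has valuation at least $N$, then $|g|_\sigma\le\sigma^N$ for $\sigma$ near $1$. Equality holds if the valuation is $N$.

*A good basis.* The $k((\pi))$-space $\bar D=D^\dagger(T)/\varpi$ has a $\Gamma_1$-stable lattice, and $\gamma$ is unipotent on it modulo $\pi$. Choose a basis that is upper triangular modulo $\pi$, and give its $i$-th vector valuation $(d-i)/d$. Then $\gamma-1$ raises the valuation of each basis vector by at least $1/d$.

Apply $\varphi^n$ with $p^n>d$, and multiply the assigned valuations by $p^n$. We obtain a basis $\bar e_i$, with valuations $w_i\ge0$, which $\gamma-1$ raises by more than $1$. Lift it to a basis $e_i$ of $D^\dagger(T)$. The norm with orthogonal basis $e_i$ and $\|e_i\|=\sigma^{w_i}$ is good for $\sigma$ near $1$. The proof of Lemma 2(a) also shows that the $\bar e_i$ form a $k((X))$-basis of $\bar D$, with $X$ acting by $Y$.

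*Reduction modulo $\varpi$.* Choose $x_1,\dots,x_d\in H^1_{\rm Iw}(\mathbb Q_p,T)$ forming a basis over the discrete valuation ring $\Lambda_{(\varpi)}$. Since $H^2_{\rm Iw}(\mathbb Q_p,T)$ is finitely generated over $O$, we have $z=g\bigwedge x_j$ with $g\in\Lambda_{(\varpi)}^\times$. In particular $|g|_\sigma\to1$.

The module $H^1_{\rm Iw}(\mathbb Q_p,T)/\varpi$ embeds in $\bar D$. By (4), the kernel of $\kappa$ on it lies in the finite group $\bar D^{\varphi=1}$. So the $\kappa(\bar x_j)$ are independent over $k((X))$. After multiplying the $x_j$ by a power of $X$, their coordinate matrix $\bar Q$ lies in $M_d(k[[X]])$. Let $\ell=\operatorname{ord}_X\det\bar Q$.

*Lifting.* Take an integer $N>\ell+\max w_i$ and a matrix $Q'\in M_d(O[X])$ congruent to $\bar Q$ modulo $(\varpi,X^N)$. The elements $\kappa(x_j)-\sum_iQ'_{ij}(Y)e_i$ lie in $D^\dagger(T)$, and their reductions have valuation at least $N$. So they have norm at most $\sigma^N$ for $\sigma$ near $1$.

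By Lemma 2(a), $|Q_{ij}-Q'_{ij}|_\sigma\le\sigma^{N-w_i}<\sigma^\ell$. Hence $|\det Q|_\sigma=|\det Q'|_\sigma=\sigma^\ell\to1$. Finally $|a_D|=1$ and $|u|_\sigma\to1$. ∎

## 4. The local theorem

**Theorem A.** *Let $D$ be a de Rham $(\varphi,\Gamma)$-module with a frame, and let $z$ be a basis of $\mathfrak d(D)$. For every de Rham character $\xi$ of $\Gamma/\Delta$,*
$$\lim_{\sigma\to1}|z|_\sigma=\|z(\xi)\|_{\rm dR}.$$

Together with Proposition 4 this gives:

**Corollary.** *$C_{EP}(V)$ holds for every de Rham representation $V$ of $G_{\mathbb Q_p}$ over $E$.*

Representations of $G_K$, for $K/\mathbb Q_p$ finite, are covered by inducing them to $G_{\mathbb Q_p}$. Since $\mathcal H^\times=E^\times\Lambda^\times$, the corollary also shows that Nakamura's $\varepsilon$-isomorphism for the cyclotomic deformation of a semistable representation is integral.

To prove Theorem A, put
$$f_\sigma(D)=\log|z|_\sigma-\log\|z(0)\|_{\rm dR}.$$
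This is independent of $z$ and of the frame. By Lemma 3, it suffices to prove $f_\sigma(D)\to0$ for every $D$.

### 4.1. Representations with finite image

The next result is essentially contained in [Br]. We prove it in our normalization.

**Lemma 5.** *If $\rho$ has finite image, then $C_{EP}$ holds for $\rho$ and for $\rho(1)$.*

*Proof.* By duality it suffices to treat $\rho(1)$. Consider the logarithm of the norm of an integral basis. It is independent of the lattice, by the Euler characteristic formula. It is additive in $\rho$ and invariant under conjugation of the coefficients over $\mathbb Q_p$.

*Reduction to tame characters.* By Brauer induction we may take $\rho=\operatorname{Ind}_K^{\mathbb Q_p}\eta$ for a character $\eta$. Write $\eta=\eta_p\eta'$, with $\eta_p$ of $p$-power order and $\eta'$ of order prime to $p$. If $\eta_p\ne1$, the sum of the conjugates of $\eta$ over $\mathbb Q_p(\eta')$ is
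$$\operatorname{Ind}_{K'}^K\eta'-\operatorname{Ind}_{K''}^K\eta',$$
where $K'$ and $K''$ are cut out by $\eta_p$ and $\eta_p^p$. So we may assume that $\eta$ has order prime to $p$.

Let $L/K$ be cut out by $\eta$, with group $G$. Let $K_0$ be the maximal unramified subfield of $K$, let $q=p^f$ be the residue cardinality, and let $n$ be the exponent of the different of $K$. Take $E$ large and unramified. Put $V=\rho(1)$. Let $\omega$ generate the determinant of the lattice $(O_L\otimes O(\eta))^G$ in $D_{\rm dR}(V)$.

*The element $\vartheta(\omega)$ is an integral basis.* Kummer theory gives
$$H^1_f(K,O(\eta)(1))=((1+\mathfrak m_L)\otimes O(\eta))^G,$$
and the Bloch–Kato exponential is the usual one. The $G$-modules $(1+\mathfrak m_L)/(1+\mathfrak m_L^j)$ and $\mathfrak m_L/\mathfrak m_L^j$ have the same composition factors. As $p\nmid|G|$, the exponential identifies the determinant of $(\mathfrak m_L\otimes O(\eta))^G$ with that of $H^1_f$.

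Passing from $O_L$ to $\mathfrak m_L$ multiplies $\omega$ by $q$ if $\eta$ is unramified, and by $1$ otherwise. In both cases this factor is $\sim\det(1-\varphi\mid D_{\rm cris}(V))^{-1}$, which is the factor occurring in $\vartheta$.

It remains to consider $R\Gamma_f(V^\vee)$. If $\eta\ne1$, the integral groups $H^1/H^1_f$ and $H^2$ vanish, and $\det(1-\varphi\mid D_{\rm cris}(V^\vee))$ is a unit. If $\eta=1$, these groups are dual to the unramified cohomology of $O$, which is computed by $1-\varphi$ on $O_{K_0}\otimes O$. This proves the claim.

By (2), we must now show $v(\Omega)=v(\varepsilon(V))$.

*The period.* Write $\eta(u)=\tau_0([\bar u])^{-a}$ on $O_K^\times$, where $\tau_0:K_0\to E$ is an embedding and $0\le a<q-1$. Put
$$S=\sum_{i=0}^{f-1}\left\langle\frac{p^ia}{q-1}\right\rangle,$$
where brackets denote fractional parts.

Let $b$ generate $(O_L\otimes O(\eta))^G$ over $O_K\otimes O$. Then
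$$\Omega^{-1}\sim\operatorname{disc}(K)^{1/2}\prod_\tau\tau(b),$$
where $\tau$ runs over the embeddings of $K$, each extended to $L$. The element $\tau(b)$ has the least non-negative valuation among $\eta^{-1}$-eigenvectors of inertia. A unit $u$ acts on a $(q-1)$-st root of a uniformizer by $[\bar u]$. So if $\tau_0=\tau\circ\mathrm{Frob}^i$ on $K_0$, then
$$v(\tau b)=\langle p^ia/(q-1)\rangle/[K:K_0].$$
Thus $v(\Omega)=-fn/2-S$.

*The local constant.* For self-dual measures, $\varepsilon$ is inductive up to a root of unity. Tate's formula [Ta, (3.2.6)] gives $\varepsilon(V)\sim q^{-n/2}$ if $a=0$. If $a\ne0$, it gives
$$\varepsilon(V)\sim q^{-n/2-1}g(\eta^{-1})\sim q^{-n/2}g(\eta)^{-1},$$
where $g(\eta)=\sum_u\eta(u)\zeta_p^{\operatorname{Tr}u}$ is the Gauss sum of the residue field. Stickelberger's theorem says $v(g(\eta))=S$. ∎

### 4.2. Rank one

**Lemma 6.** *If $D$ has rank one, then $f_\sigma(D)=0$ for $\sigma$ near $1$.*

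*Proof.* By (3) and (4), $\kappa(x_D)=a_D^{-1}\mathbf e$, so $|x_D|_\sigma=1$. By (F4), $\|x_D(\xi)\|_{\rm dR}$ is independent of $\xi$. After twisting, we may therefore assume that $\Gamma$ acts on $\mathbf e$ by a finite character $\eta$ of conductor $p^n$ with $n\ge2$. Then $\vartheta_D^{-1}=\exp^*$.

For large $N$, the operator $1-\varphi$ is bijective on $\pi^N\mathcal R^+\mathbf e$. The operator $\prod_{0\le j<N}(\gamma-\eta(\gamma)\chi(\gamma)^j)$ kills $\mathcal R^+\mathbf e/\pi^N$, and so carries $x_D$ into $\mathcal R^+\mathbf e$. It does not vanish at $X=0$.

For $x\in(\mathcal R^+\mathbf e)^{\psi=1}$, the projection of $\iota_mx$ to the $\Gamma$-invariants is independent of $m\ge n$. The projection of $\iota_n\varphi x$ is zero, because $\eta$ has conductor $p^n$. So (3) and (F3) give
$$\exp^*x_D(0)=\frac{p^{1-n}g(\eta)}{\log\chi(\gamma)\,a_D^{\,n}}\;\iota_n(\varphi^n\mathbf e),\qquad g(\eta)=\sum_{a\in(\mathbb Z/p^n)^\times}\eta(a)\zeta_{p^n}^a.$$
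Since $\varepsilon(D)=a_D^ng(\eta^{-1})$ and $g(\eta)g(\eta^{-1})=\pm p^n$, formula (2) gives $\|x_D(0)\|_{\rm dR}=1$. ∎

### 4.3. Changing the Hodge filtration

Suppose that $W(D)$ is absolutely irreducible of dimension $d\ge2$. By (F2), $D$ has no submodule of rank one. So $H^0$ and $H^2$ vanish for all twists of $D$, and $M(D)$ is free with $\mathfrak d(D)=\det M(D)$. For $D$ and its de Rham twists, (F3) reduces to
$$0\to t_D\xrightarrow{\exp}H^1(D)\xrightarrow{\exp^*}\mathrm{Fil}^0D_{\rm dR}(D)\to0.\tag{6}$$

**Lemma 7.** *For such $D$ and any modification $D'$, we have $f_\sigma(D')=f_\sigma(D)$ for $\sigma$ near $1$.*

The comparison of de Rham norms in the proof follows [Na14] and [IN].

*Proof.* Any two filtrations are joined by a chain of elementary changes. So assume $D'\subset D$ is obtained by replacing one step $\mathrm{Fil}^{-j}$ by a hyperplane in it. Then one weight $j$ becomes $j+1$, and $(\nabla-j)D\subset D'$. Use the frame $t\mathbf e$ for $D'$. Then $a_{D'}=pa_D$, while $\Omega$ and $\varepsilon$ are unchanged.

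The quotient $M(D)/M(D')$ is killed by $\nabla-j$, whose zeros are simple. By (6) applied to twists, its fibre at each zero has dimension one. Hence $z'=(\nabla-j)z$ is a basis of $\mathfrak d(D')$.

We have $D'_\sigma=D_\sigma$, and $|\nabla-j|_\sigma=p\,|t|_\sigma$ for $\sigma$ near $1$. So (5) gives
$$|z'|_\sigma=|p|\;|t|_\sigma^{-1}\;|\nabla-j|_\sigma\;|z|_\sigma=|z|_\sigma.$$

It remains to compare the de Rham norms. If $j\ne0$, the sequences (6) for $D$ and $D'$ coincide. Moreover $z'(0)=-jz(0)$ and $\Gamma^*(D')=j\,\Gamma^*(D)$. So the norms agree.

Let $j=0$, so that $\Gamma^*(D')=\Gamma^*(D)$. Choose $x_1,\dots,x_d\in M(D)$ forming a basis locally at $X=0$, such that $\nabla x_1,x_2,\dots,x_d$ is a local basis of $M(D')$. Put $u=\exp^*x_1(0)$. It generates the line
$$\mathrm{Fil}^0D_{\rm dR}(D)/\mathrm{Fil}^0D_{\rm dR}(D')=\ker(t_{D'}\to t_D).$$

Apply $\nabla/(\gamma-1)$ to the congruence defining $u$ in (F3). It shows that $\tilde u=\frac{\nabla}{\gamma-1}x_1$ satisfies $\iota_n\tilde u\equiv u\bmod D_{\rm dif}^+(D')$. Hence $\exp_{D'}(u)=(\nabla x_1)(0)$.

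The classes $x_2(0),\dots,x_d(0)$ form a basis of the image of $H^1(D')$ in $H^1(D)$. This image is an extension of $\mathrm{Fil}^0D_{\rm dR}(D')$ by $t_D$. Under $\vartheta_D^{-1}$ and $\vartheta_{D'}^{-1}$, our two bases therefore both map to $u$ tensored with the determinant of these classes. ∎

### 4.4. Unramified twists

Let $\rho$ be absolutely irreducible with finite image, of dimension $d\ge2$. Let $D_\alpha$ be $D_{\rm rig}(\rho)$ with $\varphi$ multiplied by $\alpha$. Fix a closed annulus $\operatorname{Sp}A\subset\mathbb G_m$.

**Lemma 8.** *For $\sigma$ near $1$, $f_\sigma(D_\alpha)$ is an affine function of $\log|\alpha|$ on $\operatorname{Sp}A$.*

*Proof.* Let $D_A$ be the family of the $D_\alpha$ and put $M_A=(D_A^{\psi=1})^\Delta$. The $\Gamma$-action does not depend on $\alpha$. So $\kappa$ maps $M_A$ to
$$N=D_{\rm rig}(\rho)_\sigma^\natural\,\widehat\otimes\,A,$$
a free module of rank $d$ over the $B_\sigma^\natural$-affinoid algebra $B=B_\sigma^\natural\widehat\otimes A$.

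*Step 1: $\kappa(M_A)$ generates $N$.* (Compare [KPX, §4.3].) Fix $r$ near $1$ in our sequence and put $r'=r^{1/p}$. By Lemma 1 we may take $\sigma>r$ larger than the spectral radius of $\gamma-1$ on the circle $|\pi|=r'$.

Let $Z=N/B\kappa(M_A)$. It is a Banach module, since submodules of $N$ are closed. Let $\lambda:D_A^{[r',1)}\to Z$ be the projection to $\Delta$-invariants followed by $\kappa$.

The cokernel of $\psi-1$ on $D_A$ is finite over $A$ with zero fibres, so it vanishes. By (1), $\psi-1$ is surjective on the Fréchet space $D_A^{[r,1)}$, and $\lambda$ kills its kernel. The open mapping theorem gives a continuous map $\mu$ with $\lambda=\mu\circ(\psi-1)$ on this space. Put
$$\nu=\lambda-\mu\psi:\ D_A^{[r',1)}\longrightarrow Z.$$
This map is continuous and $\Gamma_1$-equivariant. It kills $(1-\varphi)D_A^{[r,1)}$, because $\lambda\varphi=0$.

Use the Gauss norms of coordinates in a fixed basis of $D_A^{[r,1)}$. By continuity, for some radius $\tau\ge r'$,
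$$\|\nu(y)\|\le C\max(\|y\|_{r'},\|y\|_\tau).$$
Split $y=y^-+y^+$ into negative and non-negative powers of $\pi$. We have $\|y^-\|_\tau\le\|y\|_{r'}$. Also $\nu(y^+)=\nu(\varphi y^+)$, which is bounded by a constant times $\|y^+\|_{\tau^p}$. So we may replace $\tau$ by $\max(\tau^p,r')$, at the cost of changing $C$. After finitely many steps, $\|\nu(y)\|\le C'\|y\|_{r'}$.

By our choice of $\sigma$,
$$\nu(y)=X^{-n}\nu((\gamma-1)^ny)\longrightarrow0.$$
Thus $\nu=0$, and $\lambda$ vanishes on $\ker\psi$. For $y\in D_A^{[r,1)}$, the element $(1+\pi)\varphi y$ lies in $\ker\psi$, and $\lambda$ sends it to the class of $y/(p-1)$. Such $y$ are dense in $N$. Hence $Z=0$.

*Step 2.* Let $U$ be a closed disc in $|X|<1$ whose radius lies in $p^{\mathbb Q}$ and exceeds $\sigma$. By (F1), $M_A$ defines a vector bundle of rank $d$ on $U\times\operatorname{Sp}A$. Line bundles on the product of a closed disc and a closed annulus are trivial [vdP, Theorem 3.25]. Choose a basis $z$ of its determinant. Units on $U$ have constant absolute value, so $z_\alpha$ may be used to compute $f_\sigma(D_\alpha)$.

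By Step 1, the coordinate of $(\det\kappa)(z)$ is a unit of $B$. A unit on an annulus over a complete field has absolute value $c|\alpha|^j$ for some $c>0$ and $j\in\mathbb Z$. Since $a_{D_\alpha}=\alpha^da_{D_1}$, it follows that $\log|z_\alpha|_\sigma$ is affine in $\log|\alpha|$.

All weights of $D_\alpha$ are zero, so $\vartheta^{-1}=\det\exp^*$. Compute $D_{\rm dR}(D_\alpha)$ and $\exp^*$ at one fixed large level $n$. The first is then independent of $\alpha$, and the second is analytic in $\alpha$ by (F3). By (6), $(\det\exp^*)(z_\alpha(0))$ never vanishes, so it is given by a unit of $A$. Finally, $\Omega$ and $\varepsilon(D_\alpha)$ are monomials in $\alpha$. So $\log\|z_\alpha(0)\|_{\rm dR}$ is affine as well. ∎

### 4.5. Proof of Theorem A

By Lemma 3 and (F4), $f_\sigma$ is additive in exact sequences. By (F2) and Lemma 6, we may assume that $W(D)$ is absolutely irreducible of dimension at least $2$. It is then an unramified twist of a representation $\rho$ with finite image. So $D$ is a modification of some $D_{\alpha_0}$.

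By Proposition 4 and Lemma 5, $f_\sigma$ tends to zero for $D_{\rm rig}(\rho)=D_1$ and for $D_{\rm rig}(\rho(1))\simeq tD_{1/p}$. By Lemma 7 it tends to zero for $D_{1/p}$.

Apply Lemma 8 to an annulus containing $1$, $1/p$ and $\alpha_0$. Affine functions that tend to zero at two distinct points tend to zero everywhere. Hence $f_\sigma(D_{\alpha_0})\to0$, and Lemma 7 gives $f_\sigma(D)\to0$. ∎

## 5. The extra zero formula

Let $V$ be an $E$-representation of $G_{\mathbb Q}$, unramified outside a finite set $S\ni p$ and de Rham at $p$. Fix a stable lattice $T$. Let $\mathbf D\subset D_{\rm rig}(V)$ be a saturated submodule of rank $d_+=\dim V^{c=1}$, with a frame $\mathbf e$.

### The $L$-function

Let $C^{\rm str}$ be the Iwasawa Selmer complex of $T$ over $\Lambda$ [Ne], with the unramified local condition at $\ell\ne p$ and the zero condition at $p$. Let $C$ be the complex over $\mathcal H$ obtained by using $C_{\rm Iw}(\mathbf D)$ at $p$ instead [Po]. The triangle $C^{\rm str}\otimes\mathcal H\to C\to C_{\rm Iw}(\mathbf D)$ gives
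$${\det}_{\mathcal H}^{-1}C={\det}_\Lambda^{-1}C^{\rm str}\otimes_\Lambda\mathfrak d(\mathbf D).$$
Choose a $\Lambda$-basis $b$ of the first factor. By Theorem A, the second has a basis $z$ with $\lim|z|_\sigma=1$, unique up to $\Lambda^\times$.

**Definition.** If $C\otimes\mathcal K$ is acyclic, let $L(T,\mathbf D)\in\mathcal K$ be the image of $b\otimes z$ under the resulting trivialization. Otherwise put $L(T,\mathbf D)=0$.

This element is well defined up to $\Lambda^\times$. By Lemma 3 it commutes with twisting by characters of $\Gamma/\Delta$. Applied to twists, the theorem below therefore describes this same function at every de Rham character where its hypotheses hold.

If $\mathbf D$ comes from a subrepresentation of $V|_{G_{\mathbb Q_p}}$ and the frame is integral, Proposition 4 shows that $L(T,\mathbf D)$ is the characteristic element of the usual Selmer complex over $\Lambda$.

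### The invariants

Assume $H^0(\mathbb Q,V)=H^0(\mathbb Q,V^\vee)=0$. A subscript $0$ denotes the fibre over $E$ at $s=0$. Comparison with the Bloch–Kato Selmer complex gives
$${\det}^{-1}C_0^{\rm str}=\det H^1_f(V)\otimes\det H^1_f(V^\vee)\otimes{\det}^{-1}t_V.$$
Fix a basis $w$ of this line and define $\mathrm{BK}(T)$ by $b(0)=\mathrm{BK}(T)\,w$.

This is the usual Bloch–Kato number, denoted $i_{\omega_M,p}(\Delta_{EP}(T))/\Omega_M^{(\acute et,p)}$ in [Be14]. For $E=\mathbb Q_p$ and integral bases of the Selmer groups, [FP, II.5.6.3] gives
$$\mathrm{BK}(T)\sim\frac{\#\text{Ш}(T^\vee)\,\mathrm{Tam}^0(T)}{\#H^0(\mathbb Q,V/T)\;\#H^0(\mathbb Q,V^\vee/T^\vee)}.$$

By global duality, $C_0$ has cohomology only in degrees $1$ and $2$. Its Euler characteristic is zero because $\mathbf D$ has rank $d_+$. Let $m$ be the common dimension of the two groups, and let
$$\beta:H^1(C_0)\to H^2(C_0)$$
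be the Bockstein map for the parameter $s$.

Fix a basis $\omega$ of $\det D_{\rm dR}(\mathbf D)$, with period $\Omega$ as in §2. Let $\mathrm{Reg}$ be the determinant of $\beta$ in the basis $w\otimes\vartheta_{\mathbf D}(\omega)$ of $\det^{-1}C_0$.

**Theorem B.** *Let $V$ be de Rham at $p$, with $H^0(\mathbb Q,V)=H^0(\mathbb Q,V^\vee)=0$. Put $L=L(T,\mathbf D)$.*

**(i)** *We have $\operatorname{ord}_{s=0}L\ge m$, and*
$$\lim_{s\to0}s^{-m}L\ \sim\ \frac{\Gamma^*(\mathbf D)\,\Omega}{\varepsilon(\mathbf D)}\cdot\mathrm{Reg}\cdot\mathrm{BK}(T).$$
*The order equals $m$ if and only if $C$ has torsion cohomology and is semisimple at $s=0$. In that case the weak Leopoldt conjecture holds for $V$ and $V^\vee$ over the cyclotomic $\mathbb Z_p$-extension.*

**(ii)** *Suppose also that $H^1_f(V^\vee)=0$ and $D_{\rm cris}(V)^{\varphi=1}=0$. Suppose that $\mathbf D$ is regular, meaning that*
$$(\log\circ\operatorname{loc}_p,\ \mathrm{pr}):H^1_f(V)\oplus D_{\rm dR}(\mathbf D)\longrightarrow t_V$$
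*is an isomorphism. Let $R$ be its determinant with respect to $w$ and $\omega$. Put $P=D_{\rm cris}(\mathbf D^\vee)$ and $e=\dim P^{\varphi=1}$.*

*Then $m=e$, and $\beta$ is a map from the kernel to the cokernel of $1-{}^t\varphi$ on $P^*$. Choose any $\tilde\beta\in\operatorname{End}P^*$ inducing $\beta$, and let $\mathcal L^\sharp$ be the coefficient of $s^e$ in $\det(1-{}^t\varphi+s\tilde\beta)$. Then*
$$\lim_{s\to0}s^{-e}L\ \sim\ \frac{\Gamma^*(\mathbf D)\,\Omega}{\varepsilon(\mathbf D)}\cdot\mathcal L^\sharp\cdot\det\!\left(1-\varphi\ \Big|\ \frac{D_{\rm cris}(V)}{D_{\rm cris}(\mathbf D)}\right)\cdot R\cdot\mathrm{BK}(T).\tag{7}$$
*In particular, the order is exactly $e$ if and only if $\mathcal L^\sharp\ne0$.*

*If $\varphi$ is semisimple at $1$ on $P$, identify the kernel with the cokernel and put $\mathcal L=\det\beta$. Then $\mathcal L^\sharp=\mathcal L\cdot\det(1-\varphi\mid P/P^{\varphi=1})$.*

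**(iii)** *In the crystalline setting of [Be14], let $N$ be a lattice in $D_{\rm cris}(\mathbf D)$ and let $h_i$ be the weights of $\mathbf D$. Let $\omega$ generate $\det N$ and take $\mathbf e=t^{\sum h_i}\omega$. Then $\mathcal L$ is Benois's invariant up to sign. Up to $\Lambda^\times$, his function is*
$$L_{{\rm Iw},h}(T,N)=L(T,\mathbf D)\cdot\prod_i\prod_{j=h_i}^{h-1}(\nabla-j).\tag{8}$$

In the setting of (iii) we have $\Omega=\varepsilon(\mathbf D)=1$. The product in (8) takes the value $\pm(h-1)!^{\,d_+}/\Gamma^*(\mathbf D)$ at $s=0$. So (7) specializes to [Be14, Theorem 5.2.5 and Corollary 5.2.8].

*Proof of (i).* We use Bockstein descent, as in [Ne]. Over the discrete valuation ring $\mathcal H_{(s)}$, the complex $C$ has a minimal model
$$\mathcal H_{(s)}^m\xrightarrow{\ sJ(s)\ }\mathcal H_{(s)}^m$$
in degrees $1,2$, and $J(0)=\beta$. Choose its bases to have determinant $b\otimes z$. Then $L=s^m\det J(s)$, including when this is zero.

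Theorem A gives $\|z(0)\|_{\rm dR}=1$. By (2), $z(0)$ is a unit multiple of $\Gamma^*(\mathbf D)\,\Omega\,\varepsilon(\mathbf D)^{-1}\vartheta_{\mathbf D}(\omega)$. Together with $b(0)=\mathrm{BK}(T)w$, this proves the formula.

The matrix $J(0)$ is invertible exactly when the cohomology of the minimal model is killed by $s$. This is the stated criterion.

Suppose $C$ has torsion cohomology. The local groups $H^2_{\rm Iw}$ are torsion, so $H^2_{{\rm Iw},S}(T)$ is torsion. Also $H^1(C^{\rm str})\otimes\mathcal H$ embeds in $H^1(C)$, so it is torsion. By Poitou–Tate duality its rank is that of $H^2_{{\rm Iw},S}(T^\vee)$. This proves both weak Leopoldt statements.

*Proof of (ii).* Regularity gives $\mathrm{Fil}^0D_{\rm dR}(\mathbf D)=0$, hence $t_{\mathbf D^\vee}=0$. The operator $1-\varphi$ is invertible on $D_{\rm cris}(V)$ and on its subspace $D_{\rm cris}(\mathbf D)$. So the exponential maps identify
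$$R\Gamma_f(\mathbf D)=D_{\rm dR}(\mathbf D)[-1],\qquad R\Gamma_f(\mathbb Q_p,V)=t_V[-1].$$
The global Bloch–Kato Selmer complex is $H^1_f(V)[-1]$.

Let $C_f$ be the Selmer complex with local condition $R\Gamma_f(\mathbf D)$ at $p$. It is represented in degrees $1,2$ by the regularity map, and so is acyclic. By (F3), there is a triangle
$$C_f\longrightarrow C_0\longrightarrow[P^*\xrightarrow{1-{}^t\varphi}P^*],$$
with the last complex in degrees $1,2$. This proves $m=e$ and identifies the source and target of $\beta$.

Decompose $w\otimes\vartheta_{\mathbf D}(\omega)$ along this triangle. The cancellation in (F3) sends a basis of the determinant of a tangent space to $\det(1-\varphi\mid D_{\rm cris})^{-1}$ times its exponential. The acyclic complex $C_f$ therefore contributes
$$R\cdot\frac{\det(1-\varphi\mid D_{\rm cris}(V))}{\det(1-\varphi\mid D_{\rm cris}(\mathbf D))}.$$

The other factor is the identity element of $\det P^*\otimes\det^{-1}P^*$. Its contribution is the product of $\det\beta$ and the determinant of the isomorphism $P^*/\ker\to\operatorname{im}$ induced by $1-{}^t\varphi$. Writing $1-{}^t\varphi+s\tilde\beta$ in blocks shows that this product is $\mathcal L^\sharp$, for any choice of $\tilde\beta$. Now (7) follows from (i). In the semisimple case $P^*=\ker\oplus\operatorname{im}$, which gives the last assertion.

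*Proof of (iii).* Bockstein maps are functorial for $C\to C_{\rm Iw}(\mathbf D)$. So, up to sign, $\beta$ is the composite
$$H^1(C_0)\to H^1(\mathbf D)\xrightarrow{\cup\log\chi}H^2(\mathbf D).$$

In Benois's setting, $H^1(C_0)$ is his space $H^1(D,V)$. Also $H^2(\mathbf D)=H^2(W)$, where $W=\bigoplus_i\mathcal R(|x|x^{m_i})$ is his exceptional quotient. By [Be11, §1.5], his basis $\alpha_m^*,\beta_m^*$ of $H^1(\mathcal R(|x|x^m))$ is dual, up to signs, to the $\log\chi$ class and the unramified class of the dual module. Hence $\beta$ is $\pm\rho_{D,f}$, and the natural map from the kernel to the cokernel is $\pm\rho_{D,c}$. Thus $\mathcal L=\pm\det(\rho_{D,f}\rho_{D,c}^{-1})$, which is his definition.

His local condition at $p$ is $\mathrm{Exp}_{V,h}$ on $N\otimes\Lambda$. Up to a unit, it is given by Berger's formula [Be14, §2.2.3]:
$$y\longmapsto\prod_{j=0}^{h-1}(\nabla-j)\,(1-\varphi)^{-1}\sum_{\tau\in\Delta}\tau((1+\pi)y).$$
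This takes values in $M(\mathbf D)\otimes\mathcal K$. The factor relating the two $L$-functions is therefore $(\det\mathrm{Exp}_{V,h})(\omega)/z$.

Enlarge $E$ and triangulate $\mathbf D$ by a $\varphi$-stable flag. Let the graded pieces be $D_i=\mathcal R\mathbf e_i$, of weights $h_i\ge1$, with $\bigotimes\mathbf e_i=\mathbf e$. On $D_i$,
$$\prod_{j=0}^{h_i-1}(\nabla-j)\big((1+\pi)t^{-h_i}\mathbf e_i\big)=(1+\pi)\mathbf e_i.$$
By (3), the map $\mathrm{Exp}$ thus sends $t^{-h_i}\mathbf e_i$ to a unit times $\prod_{j=h_i}^{h-1}(\nabla-j)\,x_{D_i}$.

By (F4), $\bigotimes_ix_{D_i}$ is a basis of $\mathfrak d(\mathbf D)$. By Lemma 3 and the proof of Lemma 6, its boundary norm is $1$. It therefore equals $z$ up to $\Lambda^\times$, which proves (8). ∎
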